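\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{WEYL'S TWO-TERM LAW FOR PLANAR DOMAINS WITH ROUGH BOUNDARY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Weyl's conjecture on the second term of the Dirichlet counting function for every bounded planar domain of class $C^{1,1}$. Neither convexity nor a dynamical condition is assumed. More generally, we treat $C^{1,\alpha}$ domains whose tangent is, at almost every point, either approximately differentiable or oscillating like a Weierstrass function. The main step is to show that periodic billiard trajectories in these domains have measure zero.
\end{abstract}

\noindent\emph{Keywords:} Dirichlet Laplacian; Weyl's conjecture; Ivrii's conjecture; Billiards.

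\section{Introduction and main result}

\subsection{Introduction}

Let $\Omega\subset\R^2$ be a bounded domain with Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\dots$, and let $N_\Omega(h)$ be the number of eigenvalues below $h^{-2}$. Weyl's conjecture of 1913 asserts that
\begin{equation}\label{weyl}
N_\Omega(h)=\frac{|\Omega|}{4\pi}\,h^{-2}-\frac{|\partial\Omega|}{4\pi}\,h^{-1}+o(h^{-1}),\qquad h\to0+.
\end{equation}

Averaged versions of \eqref{weyl} need little regularity. Frank and Geisinger \cite{FG} obtained both terms for eigenvalue sums on $C^{1,\alpha}$ domains. Frank and Larson \cite{FL1,FL2} reached Lipschitz domains and Riesz means of every positive order.

The counting function itself is sensitive to the billiard flow. Ivrii \cite{Iv1} proved \eqref{weyl} for smooth domains in which the periodic trajectories have measure zero. Later he weakened the smoothness assumption. We use his result \cite{Iv2} in the form recorded in the introduction of \cite{FL1}.
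\begin{itemize}
\item[(I)] \emph{Suppose that $\partial\Omega\in C^1$ and that the derivatives of the charts have modulus of continuity $o(|\log r|^{-1})$. If the periodic billiard trajectories have measure zero, then \eqref{weyl} holds.}
\end{itemize}
Ivrii conjectured that the dynamical hypothesis is superfluous. It was verified for special classes, such as convex analytic domains \cite{SV}, and for the periods three \cite{Ry} and four \cite{GK}. The smooth planar case was settled in the recent preprint \cite{P}.
\begin{itemize}
\item[(S)] \emph{In a bounded planar domain with $C^\infty$ boundary, the periodic billiard trajectories have measure zero.}
\end{itemize}

This leaves a gap between the regularity needed for averages and that needed for \eqref{weyl}. For a smooth boundary, a set of positive measure of trajectories of period $n$ forces the return map to agree with the identity to infinite order at some point. For a $C^2$ boundary one gets only three equations for $n$ curvatures. For a $C^{1,\alpha}$ boundary the return map need not be differentiable anywhere. Our aim is to prove \eqref{weyl} in these situations.

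\subsection{Main result}

Let $f\in C^1$ be a chart of $\partial\Omega$, so that a boundary arc is the graph of $f$ in Cartesian coordinates. We call $s$ a \emph{curvature point} if $f'$ is approximately differentiable at $s$. We call $s$ a \emph{Weierstrass point} if $|I|^{-1}\osc_I f'\to\infty$ as the interval $I\ni s$ shrinks, and if for some integer $K\ge1$
\begin{equation}\label{doubling}
\osc_J f'\le K\Big(\frac{|J|}{|I|}\Big)^{1/K}\osc_I f'
\end{equation}
holds for all intervals with $s\in J\subset I$ and $0<|I|\le1/K$. A $C^1$ boundary is \emph{admissible} if it is covered by charts in which almost every point is of one of these two kinds.

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be a bounded domain with admissible boundary of class $C^{1,\alpha}$, $0<\alpha\le1$. Then \eqref{weyl} holds. In particular, it holds for every bounded planar domain of class $C^{1,1}$.
\end{theorem}

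All boundaries of class $W^{2,p}$, $p>1$, are covered. So are boundaries with $\osc_I f'\asymp|I|^\alpha$, $\alpha<1$, which have no classical curvature anywhere. An example is $f'(s)=\sum_j b^{-\alpha j}\cos(b^js)$ with large $b$. The two kinds of points may be mixed arbitrarily, and $\Omega$ may have holes.

By (I), Theorem \ref{main} follows from the next result, which is what we prove.

\begin{theorem}\label{billiard}
In a bounded planar domain with admissible $C^1$ boundary, the periodic billiard trajectories have measure zero.
\end{theorem}

We use (S) as an input. It is applied to a different domain, built from a hypothetical counterexample. We do not settle the case of an arbitrary $C^{1,\alpha}$ or Lipschitz boundary, nor that of higher dimensions.

\subsection{Strategy of the proof}\label{strategy}

We describe an oriented line by its direction $v=(\cos\phi,\sin\phi)$ and by $p=x\cdot v^\perp$, where $x$ is any of its points. For lines meeting a $C^1$ arc $\gamma(s)$ transversally, $(s,\phi)$ are $C^1$ coordinates and
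\[
dp\wedge d\phi=\gamma'(s)\cdot v^\perp\,ds\wedge d\phi .
\]
Reflection is the map $\phi\mapsto2\tau(s)-\phi$, where $\tau$ is the tangent angle. It is a local homeomorphism preserving the measure $dp\,d\phi$, and it preserves $dp\wedge d\phi$ when $\tau$ is differentiable. The lines tangent to $\partial\Omega$ form a null set, by Sard's theorem for $C^1$ maps of the plane. So we consider only transversal reflections.

Suppose that Theorem \ref{billiard} fails. Then there is a set $P$ of positive measure of trajectories of some period $n$, all close to one of them. They are reflected at points $x_j=\gamma_j(s_j)$, $j\in\Z$. Here the \emph{mirror} $\gamma_j=\gamma_{j+n}$ is the graph of a chart $f_j$, and $s_{j+n}=s_j$ on $P$. Let $L_j$ be the line from $x_j$ to $x_{j+1}$, with direction $v_j$ and angle $\phi_j$. Any $L_j$ can serve as a coordinate on $P$, and the preimage of a null set under $s_j$ is null. We may always replace $P$ by a subset of positive measure.

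Let $f_j^{(1)}=f_j'$, and let $f_j^{(l+1)}$ be the approximate derivative of $f_j^{(l)}$, where it exists. The \emph{order} $k_j\in\{1,2,\dots,\infty\}$ of the index $j$ is the supremum of those $l$ for which $f_j^{(l)}(s_j)$ exists. We may assume that all orders are constant on $P$, and that $s_j$ is a Weierstrass point whenever $k_j=1$.

Let $a<b\le a+n$, and suppose that $k_j\ge2$ for $a<j<b$. Then $s_a,\dots,s_b$ are approximately differentiable functions of $L_a$. We call $a$ and $b$ \emph{conjugate} if, in addition, $ds_a\wedge ds_b=0$. This means that the rays leaving $x_a$ focus at $x_b$ to first order. We may assume that each of these forms vanishes everywhere or nowhere on $P$.

The first step produces a conjugate pair, even if the return map has no derivative.

\begin{proposition}\label{rough}
If some index has order one, then there are two conjugate indices of order one.
\end{proposition}

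In the second step we show that the mirrors between a minimal conjugate pair have infinite order and act on lines as an isometry. Whitney's extension theorem does not turn these mirrors into smooth ones, since iterated approximate derivatives need not form a Whitney jet \cite{Ko}. We therefore use power series.

Consider a bi-infinite broken line with distinct consecutive vertices. Suppose that through each vertex passes a formal curve $\gamma_j$, the graph of a real formal power series, at which the broken line is reflected transversally. Then $L_j$ and $s_j$ are defined as formal series in the two coordinates of $L_0$. We call these data a \emph{cycle} if there are $n'\ge1$ and an isometry $g$ of the plane such that
\[
\gamma_{j+n'}=g\gamma_j,\qquad L_{j+n'}=gL_j\qquad(j\in\Z),
\]
and if each series $ds_i\wedge ds_j$ either is zero or does not vanish at the base point.

\begin{proposition}\label{conjugate}
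If all indices have infinite order, or if two indices of finite order are conjugate, then a cycle exists.
\end{proposition}

In the third step we pass to a convergent cycle and fold it, with flat mirrors, into a smooth domain that violates (S).

\begin{proposition}\label{nocycle}
There is no cycle.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{billiard}]
If some index has order one, Proposition \ref{rough} gives two conjugate indices of finite order. If all orders are at least two and $k_a<\infty$ for some $a$, then $a$ and $a+n$ are conjugate, because $s_{a+n}=s_a$. In the remaining case all orders are infinite. Thus Proposition \ref{conjugate} always yields a cycle, contrary to Proposition \ref{nocycle}.
\end{proof}

Section \ref{sec:reg} contains a regularity lemma and the proof of Proposition \ref{rough}. Proposition \ref{conjugate} is proved in Section \ref{sec:conj} and Proposition \ref{nocycle} in Section \ref{sec:cycles}.

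\section{Regularity and oscillation}\label{sec:reg}

A measurable function is approximately differentiable almost everywhere on a set if and only if that set is, up to a null set, a countable union of pieces on which the function is Lipschitz. One may also require that it agree with a $C^1$ function on each piece \cite[3.1.8, 3.1.16]{Fe}. Hence the chain rule holds almost everywhere if the outer function is $C^1$, or if the inner function pulls null sets back to null sets.

\subsection{Gaining one derivative}

The following lemma is in the spirit of the regularity theory of functional equations \cite{Ja}. We need it for an equation that holds only on a set of positive measure, with inner functions that have only one derivative.

\begin{lemma}\label{gain}
Let $P\subset\R^2$ be measurable. Let $s_1,\dots,s_d$ and the vector-valued function $z$ be approximately differentiable on $P$, with $ds_i\ne0$ and $ds_i\wedge ds_j\ne0$ for $i\ne j$. Let $\psi_1,\dots,\psi_d$ be measurable functions of one variable and let $F$ be $C^1$. Suppose that on $P$
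\[
F\big(z,\psi_1(s_1),\dots,\psi_d(s_d)\big)=0,\qquad \frac{\partial F}{\partial\psi_j}\ne0\quad(1\le j\le d).
\]
Then each $\psi_j$ is approximately differentiable at $s_j(x)$ for almost every $x\in P$.
\end{lemma}

\begin{proof}
It suffices to show that, if $|P|>0$, there is $P'\subset P$ of positive measure such that each $\psi_j$ is Lipschitz on $s_j(P')$. Indeed, this can then be applied to the set where the conclusion fails.

\emph{Step 1: Normalization.} We may assume that $P$ is compact, that $z$ and $s_j$ are $C^1$, and that $\psi_j\circ s_j$ is continuous on $P$. We zoom in at a density point and change $s_j$ and $\psi_j$ affinely. Write $B=\{|x|<3\}$ and
\[
\delta_j(x,y)=\psi_j(s_j(y))-\psi_j(s_j(x)).
\]
There are pairwise non-parallel unit vectors $e_j$ such that, for any $\varepsilon>0$, we can arrange $s_j(0)=0$, $|\nabla s_j-e_j|\le\varepsilon$ on $B$, $|B\setminus P|\le\varepsilon^2$ and
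\begin{equation}\label{sum}
\Big|\sum_j\delta_j(x,y)\Big|\le\varepsilon\sum_j|\delta_j(x,y)|+M|x-y|,\qquad x,y\in P\cap B.
\end{equation}
Here $M<\infty$ also bounds $|\psi_j\circ s_j|$ on $P\cap B$. Below, the constants $C$ and $r_0$ depend only on the vectors $e_j$, and $\varepsilon$ is small.

Let $E_j$ consist of those $t\in[-1,1]$ for which $\{s_j=t\}\cap(B\setminus P)$ has length at most $\varepsilon$. Then $E_j\subset s_j(P\cap B)$, and $|[-1,1]\setminus E_j|\le C\varepsilon$ by the coarea formula. Put
\[
A(r)=\max_j\ \sup_{t,t'\in E_j}\frac{|\psi_j(t)-\psi_j(t')|}{|t-t'|+r}.
\]
This function is finite and non-increasing for $r>0$. We show that it is bounded. Then we can take $P'=P\cap B\cap\bigcap_js_j^{-1}(E_j)$.

Fix $r\le r_0$ and write $A=A(r)$. For $t\notin E_j$ redefine $\psi_j(t)$ as
\[
\inf_{t'\in E_j}\big(\psi_j(t')+A(|t-t'|+r)\big),
\]
truncated at $\pm M$. Then $|\psi_j|\le M$ and $|\psi_j(t)-\psi_j(t')|\le A(|t-t'|+r)$ everywhere. Inequality \eqref{sum} remains true for $x,y\in P'$.

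\emph{Step 2: Almost orthogonality.} Choose $0<\eta\le1/10$ with $|e_i\cdot e_j|\le1-10\eta$ for $i\ne j$. Take non-negative $\chi,\zeta\in C_0^\infty(\R^2)$ such that $\chi$ is supported in $\{|x|<1-\eta\}$, $\chi=1$ on $\{|x|\le1-2\eta\}$ and $\zeta=1$ on $\{|x|\le20\}$. Let
\[
d\mu=r^{-2}\chi(x)\,\zeta\big((y-x)/r\big)\,dx\,dy .
\]
On the support of $\mu$ we have $|\delta_j|\le CAr$, and the complement of $P'\times P'$ has $\mu$-measure at most $C\varepsilon$. Therefore \eqref{sum} gives
\[
\int\Big|\sum_j\delta_j\Big|^2d\mu\le Cr^2(\varepsilon A^2+M^2).
\]
For $i\ne j$ we use the variables $t=(s_i(x),s_j(x))$ and $t+r\omega=(s_i(y),s_j(y))$. In these variables $\mu$ is supported in a fixed bounded set and has density $w(t,\omega)+O(\varepsilon)$. Here $w\in C_0^\infty(\R^4)$ is the density obtained for the linear functions $e_i\cdot x$ and $e_j\cdot x$. Moving the difference onto $w$, we find
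\[
\Big|\int w(t,\omega)\big(\psi_i(t_1+r\omega_1)-\psi_i(t_1)\big)\,dt_1\Big|\le CMr .
\]
Since $\delta_j$ does not depend on $t_1$, it follows that $|\int\delta_i\delta_j\,d\mu|\le Cr^2(\varepsilon A^2+MA)$. Hence $\int\delta_j^2\,d\mu\le Cr^2R^2$ for every $j$, where $R^2=\varepsilon A^2+MA+M^2$. Integrating along the level curves of $s_j$ yields
\begin{equation}\label{mean}
\frac1r\iint_{|t|\le1-5\eta,\ |t-t'|\le10r}|\psi_j(t)-\psi_j(t')|^2\,dt\,dt'\le Cr^2R^2 .
\end{equation}

\emph{Step 3: From the mean to every pair.} Let $t,t'\in E_i$ with $|t-t'|\le r$. Parametrize the level curves $\{s_i=t\}$ and $\{s_i=t'\}$ by the coordinate along $e_i^\perp$, as $x(\beta)$ and $y(\beta')$. Consider the pairs with $|\beta|\le\eta$ and $|\beta-\beta'|\le r$. They satisfy $|x-y|\le3r$ and $|s_j(x)|\le1-5\eta$ for $j\ne i$. For these $j$, the derivative of $s_j$ along either curve is close to $e_j\cdot e_i^\perp\ne0$.

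By the definition of $E_i$ and the bound on $|[-1,1]\setminus E_j|$, all but a fraction $C\varepsilon$ of these pairs lie in $P'\times P'$. For such pairs \eqref{sum} implies
\[
|\psi_i(t)-\psi_i(t')|\le C\sum_{j\ne i}|\delta_j(x,y)|+CMr .
\]
We average over them and use \eqref{mean}. Fixing $\varepsilon$ small enough, we obtain
\begin{equation}\label{point}
|\psi_i(t)-\psi_i(t')|\le CrR\le r\big(\tfrac12A(r)+CM\big).
\end{equation}

Now let $t,t'\in E_i$ be arbitrary and put $r'=\max(r,|t-t'|)$. If $r'\le r_0$, we apply \eqref{point} with $r'$ in place of $r$ and use $A(r')\le A(r)$. Otherwise we use $|\psi_i|\le M$. This gives $A(r)\le\frac12A(r)+CM$, so $A$ is bounded.
\end{proof}

\subsection{Reflections at Weierstrass points}

\begin{proof}[Proof of Proposition \ref{rough}]
Let $\dots<j_0<j_1<\cdots$ be the indices of order one, with $j_{i+d}=j_i+n$. Put $\sigma_i=s_{j_i}$ and $\psi_i=f'_{j_i}$. Suppose that no two consecutive indices $j_i,j_{i+1}$ are conjugate.

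Shrinking $P$, we may assume that \eqref{doubling} holds with a single $K$ at all points of $\sigma_i(P)$. We may also assume that, for every index $j$ of order at least two, the tangent angle agrees on $s_j(P)$ with a $C^1$ function. At these mirrors we use this function in the law of reflection, keeping the arc itself. The trajectories in $P$ do not change, and the passage from $L_{j_i}$ to $L_{j_{i+1}-1}$ becomes a local $C^1$ diffeomorphism.

Near almost every trajectory in $P$, non-conjugacy shows that $(\sigma_i,\sigma_{i+1})$ are $C^1$ coordinates for both of these lines. It also shows that $\sigma_{i+1}$ has non-zero derivative with respect to $\phi_{j_i}$ at fixed $\sigma_i$. The law of reflection at $x_{j_i}$ therefore reads
\begin{equation}\label{rec}
\sigma_{i+1}=F_i\big(\sigma_{i-1},\sigma_i,\psi_i(\sigma_i)\big),\qquad F_i\in C^1,\quad\partial_3F_i\ne0 .
\end{equation}
All $\sigma_i$ are continuous functions of $(\sigma_0,\sigma_1)$ in a full neighbourhood of this trajectory. We may take it to be a density point of $P$ in these coordinates.

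Let $B_r$ be the closed disc of radius $r$ around it. There is $\theta(r)\to0$ such that the convex sets
\[
B_{r,y}=\{x\in B_r:|x-y|\le\theta(r)r\},\qquad y\in P\cap B_r,
\]
cover $B_r$. Define
\[
a_i=\osc_{B_r}\sigma_i,\qquad b_i=\sup_{y\in P\cap B_r}\osc_{B_{r,y}}\sigma_i .
\]
We claim that for every $i\ge1$, as $r\to0$,
\[
a_{i-1}=O(a_i),\qquad b_i=o(a_i),\qquad a_i=o(a_{i+1}).
\]
The first two relations are clear for $i=1$, as $a_0=a_1=2r$. Assume them for some $i$. The set $I=\sigma_i(B_r)$ is an interval of length $a_i\to0$ containing a fixed Weierstrass point. Hence $\omega=\osc_I\psi_i$ satisfies $a_i=o(\omega)$, and \eqref{rec} gives $a_{i+1}\asymp\omega$. Each $\sigma_i(B_{r,y})$ is a subinterval of $I$ of length at most $b_i$ that contains $\sigma_i(y)$. By \eqref{doubling} and \eqref{rec},
\[
b_{i+1}\le C\big(a_{i-1}+a_i+(b_i/a_i)^{1/K}\omega\big)=o(\omega).
\]
This proves the claim by induction.

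On $P$ we have $\sigma_{d+1}=\sigma_1$. Since the sets $B_{r,y}$ cover $B_r$, it follows that $a_{d+1}\le a_1+2b_{d+1}=o(a_{d+1})$. This is a contradiction.
\end{proof}

\section{Conjugate mirrors}\label{sec:conj}

The computations in Sections \ref{incidence} and \ref{imaging} will be used twice: on $P$ with approximate derivatives, and for a cycle with formal derivatives. In a cycle, $a$ and $b$ are called conjugate if the series $ds_a\wedge ds_b$ is zero.

\subsection{Differentiating the incidence relation}\label{incidence}

Differentiation of $(x_j-x_{j-1})\cdot v_{j-1}^\perp=0$ and of the law of reflection gives, in positively oriented charts,
\begin{equation}\label{jacobi}
\begin{aligned}
(\gamma_j'\cdot v_{j-1}^\perp)\,ds_j&=v_{j-1}^\perp\cdot dx_{j-1}+|x_j-x_{j-1}|\,d\phi_{j-1},\\
d\phi_j&=\frac{2f_j''}{1+f_j'^2}\,ds_j-d\phi_{j-1}.
\end{aligned}
\end{equation}
In particular, $j-1$ and $j$ are never conjugate.

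Let $a<b$ be conjugate, so that $b\ge a+2$. We use the coordinates $(u,\phi)=(s_a,\phi_a)$. Then
\begin{equation}\label{fixed}
\partial_\phi x_a=\partial_\phi x_b=0 .
\end{equation}
Consider the expression $G=(x_b-x_{b-1})\cdot v_{b-1}^\perp$, which vanishes identically. Let $N\ge1$ and $0\le i\le N$. Whenever the required derivatives exist, \eqref{jacobi} and \eqref{fixed} express $\partial_u^i\partial_\phi^{N-i}G$ as a real-analytic function $F_{N,i}$ of
\[
\phi,\qquad \partial_u^lx_a,\ \partial_u^lx_b\quad(l\le i),\qquad s_j,\ f_j^{(l)}(s_j)\quad(a<j<b,\ l\le N+1).
\]
Thus $F_{N,i}=0$. Note that $F_{N,0}$ contains no derivatives of the two end mirrors.

\begin{lemma}\label{top}
For $a<j<b$ we have
\[
\frac{\partial F_{N,i}}{\partial f_j^{(N+1)}}=c_j\,(\partial_us_j)^i(\partial_\phi s_j)^{N-i}.
\]
The factor $c_j$ does not depend on $i$, and it is non-zero unless $j$ and $b$ are conjugate.
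\end{lemma}

\begin{proof}
This is a statement about finitely many derivatives at one point, so we may compute with polynomial mirrors. Let $s_j^0$ be the value of $s_j$ at that point, and add $\varepsilon(s-s_j^0)^{N+1}/(N+1)!$ to $f_j$. Let $Y_j$ be the infinitesimal rotation of $L_j$ about $x_j$. The derivative of $L_j$ with respect to $\varepsilon$, at $\varepsilon=0$, is
\[
\frac{2}{1+f_j'^2}\,\frac{(s_j-s_j^0)^N}{N!}\,Y_j+O\big(|s_j-s_j^0|^{N+1}\big).
\]
With $x_b$ held fixed, the variation $Y_j$ changes $G$ at the rate $-(\gamma_b'\cdot v_{b-1}^\perp)\,ds_b(Y_j)$. Applying $\partial_u^i\partial_\phi^{N-i}$ gives the formula, with $c_j$ a non-zero multiple of $ds_b(Y_j)$. It remains to note that $Y_j$ spans the kernel of $ds_j$.
\end{proof}

\subsection{Perfect imaging}\label{imaging}

Choose two positively oriented Cartesian frames in which $L_a$ and $L_{b-1}$ have equations $y=mx+q$ and $y'=m'x'+q'$ and are oriented by increasing abscissa. Let $\Phi(m,q)=(m',q')$ be the composition of the reflections at $\gamma_{a+1},\dots,\gamma_{b-1}$. For a parameter $t$ put
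\[
D_t=\partial_m-t\,\partial_q,\qquad Q(t)=\det\big(D_t\Phi,D_t^2\Phi\big).
\]
Then $Q$ is a polynomial in $t$ of degree at most three. Its coefficients involve only the intermediate mirrors.

Let $\xi$ and $\xi'$ be the abscissas of $x_a$ and $x_b$ in the respective frames. The vector field $D_\xi$ rotates $L_a$ about $x_a$, so it annihilates $x_a$ and $x_b$ by \eqref{fixed}. Since $x_b$ lies on $L_{b-1}$,
\begin{equation}\label{focus}
D_\xi q'=-\xi'D_\xi m' .
\end{equation}
Applying $D_\xi$ once more gives $D_\xi^2q'=-\xi'D_\xi^2m'$. As $D_\xi\xi=0$, we conclude that
\begin{equation}\label{cubic}
Q(\xi)=0 .
\end{equation}
If $Q\ne0$, this equation will show that $\gamma_a$ is as regular as the intermediate mirrors. The other case is a formal version of Maxwell's theorem on absolute optical instruments \cite[Section 4.2]{BW}.

\begin{lemma}\label{maxwell}
Let $\gamma_{a+1},\dots,\gamma_{b-1}$ be formal mirrors along a broken line $x_a,\dots,x_b$. Assume that \eqref{focus} holds at the base point and that all coefficients of $Q$ are zero as formal series. Assume also that each $ds_i\wedge ds_j$, $a<i,j<b$, is zero or does not vanish at the base point. Then these mirrors form one period of a cycle.
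\end{lemma}

\begin{proof}
By assumption, $d^2\Phi(e,e)$ is parallel to $d\Phi(e)$ for every vector $e$. Since $d\Phi$ is invertible, there are series $\theta_1,\theta_2$ with
\[
\partial_i\partial_j\Phi=\theta_i\,\partial_j\Phi+\theta_j\,\partial_i\Phi,\qquad(\partial_1,\partial_2)=(\partial_m,\partial_q).
\]
It follows that $\partial_i\log|\det d\Phi|=3\theta_i$.

Put $w=\sqrt{1+m^2}$, $w'=\sqrt{1+m'^2}$ and $\rho=w/w'$. The invariant measure is $w^{-3}dm\,dq$, so $|\det d\Phi|=\rho^{-3}$. Hence $\partial_i\rho=-\theta_i\rho$, and
\[
\partial_i\partial_j(\rho\Phi)=(\partial_i\partial_j\rho)\,\Phi .
\]
The symmetry of third derivatives gives $(\partial_1\partial_j\rho)\,\partial_2\Phi=(\partial_2\partial_j\rho)\,\partial_1\Phi$. Thus all second derivatives of $\rho$ vanish, and $\rho$, $\rho m'$, $\rho q'$ are affine functions of $(m,q)$.

In other words, $(v',p')=(1,m',q')/w'$ is a linear function of $(v,p)=(1,m,q)/w$. The identity $\rho^2+(\rho m')^2=1+m^2$ shows that $v'=Ov$ with a constant orthogonal matrix $O$. As $dp\wedge d\phi$ is preserved, $p'=(\det O)\,p+c\cdot v$ with a constant vector $c$. This is the action on lines of an isometry $g$ of the plane. So $L_{b-1}=gL_a$.

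The isometry $g$ maps the pencil of lines through $x_a$ to the pencil through $gx_a$. Hence \eqref{focus} implies $gx_a=x_b$ at the base point. The points $x_{b-1}$, $gx_a$, $gx_{a+1}$ therefore lie on $L_{b-1}$ in this order. We can thus let $\gamma_{b-1}$ be followed by $g\gamma_{a+1},\dots,g\gamma_{b-1}$, and continue periodically in both directions. The parameters $s_j$ repeat with period $b-a-1$, so the condition on the forms $ds_i\wedge ds_j$ is inherited.
\end{proof}

\subsection{Construction of a cycle}

Suppose that all indices strictly between $a$ and $b$ have infinite order. At a point of $P$, the numbers $f_j^{(l)}(s_j)/l!$, $a<j<b$, define formal mirrors. Repeated use of \eqref{jacobi} shows that the iterated approximate derivatives of $L_j$ and $s_j$ with respect to $L_a$ agree almost everywhere with the derivatives of the corresponding formal series at the base point. A function that vanishes on a set has approximate derivative zero almost everywhere on that set. This gives the following principle.
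\begin{itemize}
\item[$(*)$] An analytic identity between these functions and their derivatives that holds on a subset of $P$ also holds for the formal series at almost every point of that subset.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{conjugate}]
If all orders are infinite, we apply $(*)$ to the identity $L_n=L_0$ and to the vanishing forms $ds_i\wedge ds_j$. This gives a cycle with $g$ the identity.

Otherwise choose conjugate indices $a<b$ of finite order with $b-a$ minimal. We first show that all intermediate indices have infinite order. Suppose that their least order $k$ is finite. Then $k\ge2$ by the definition of conjugacy. Let $J$ be the set of intermediate indices of order $k$. By minimality, no element of $J$ is conjugate to $a$, to $b$ or to another element of $J$.

Consider the equation $F_{k-1,0}=0$. All its arguments are approximately differentiable, except possibly $f_j^{(k)}(s_j)$, $j\in J$. By Lemma \ref{top}, the partial derivatives with respect to these arguments are $c_j(\partial_\phi s_j)^{k-1}\ne0$. Lemma \ref{gain} shows that $f_j^{(k+1)}(s_j)$ exists almost everywhere for $j\in J$. This contradicts the definition of $J$.

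Consequently, the coefficients of $Q$ have approximate derivatives of all orders. Suppose that $Q$ is a non-zero polynomial on a set of positive measure. By \eqref{cubic}, on a smaller set of positive measure $\xi$ is a simple root of a fixed one of the polynomials $Q$, $\partial_tQ$, $\partial_t^2Q$. It is then locally an analytic function of the coefficients. So $x_a=(\xi,m\xi+q)$ has approximate derivatives of all orders in $(m,q)$, and so do $s_a$ and $f_a(s_a)$.

If $f_a^{(l)}(s_a)$ has this property, then Lemma \ref{gain} with $d=1$ shows that $f_a^{(l+1)}(s_a)$ exists almost everywhere. It equals
\[
|\nabla s_a|^{-2}\,\nabla s_a\cdot\nabla\big(f_a^{(l)}(s_a)\big)
\]
and therefore has the same property. By induction $k_a=\infty$, a contradiction.

Hence all coefficients of $Q$ vanish almost everywhere on $P$. By $(*)$, the hypotheses of Lemma \ref{maxwell} hold at almost every point, and we obtain a cycle.
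\end{proof}

\section{Non-existence of cycles}\label{sec:cycles}

\subsection{Convergence}

Glutsyuk \cite{Gl} passed from smooth to analytic mirrors by the Cartan--Kuranishi theory. Here an ordinary differential equation suffices.

\begin{lemma}\label{analytic}
If a cycle exists, then there is a cycle all of whose mirrors are given by convergent series.
\end{lemma}

\begin{proof}
Suppose that a cycle of period $n'$ has a divergent mirror $\gamma_j$. Since $j$ and $j+n'$ are conjugate, we can choose conjugate indices $a<b$ with divergent mirrors and with $b-a$ minimal. Let $J$ be the set of intermediate indices with divergent mirrors, and suppose that $N=|J|\ge1$.

By minimality and the definition of a cycle, at the base point the numbers $c_j$ and $\partial_\phi s_j$, $j\in J$, are non-zero, and the ratios $\partial_us_j/\partial_\phi s_j$ are distinct. Consider the equations
\[
F_{N,i}=0,\qquad 0\le i<N .
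\]
By Lemma \ref{top}, their Jacobian with respect to $f_j^{(N+1)}$, $j\in J$, is a non-zero multiple of a non-zero Vandermonde determinant.

Now set $u$ equal to its base value. By \eqref{fixed}, all $\partial_u^lx_a$ and $\partial_u^lx_b$ become constants. Let $y(\phi)$ be the vector formed by the series $s_j$, $a<j<b$, and $f_j^{(l)}(s_j)$, $j\in J$, $l\le N$. The intermediate mirrors outside $J$ converge. The implicit function theorem therefore expresses $f_j^{(N+1)}(s_j)$, $j\in J$, as convergent functions of $(\phi,y)$.

Together with \eqref{jacobi} and $\partial_\phi f_j^{(l)}(s_j)=f_j^{(l+1)}(s_j)\,\partial_\phi s_j$, this gives an equation $\partial_\phi y=H(\phi,y)$ with analytic $H$. Its formal solution converges. Since $\partial_\phi s_j\ne0$, it follows that $f_j$ converges for $j\in J$. This contradiction shows that $J$ is empty.

Thus $\Phi$ and the coefficients of $Q$ converge. A formal root of a non-zero polynomial with convergent coefficients is convergent. This follows from Artin's approximation theorem \cite{Ar}, because there are only finitely many roots. So if $Q\ne0$, then \eqref{cubic} shows that $x_a$ converges, and hence so does $f_a$. This contradicts the choice of $a$. Therefore $Q=0$, and Lemma \ref{maxwell} gives a cycle made of the convergent mirrors $\gamma_{a+1},\dots,\gamma_{b-1}$.
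\end{proof}

\subsection{Folding}

A convergent cycle need not close up, and its mirrors may obstruct its edges. We remove both difficulties by inserting flat mirrors.

\begin{proof}[Proof of Proposition \ref{nocycle}]
By Lemma \ref{analytic} we may assume that the mirrors are analytic arcs. Then $L_{j+n'}=gL_j$ holds for an open set of trajectories. Choose one of them that meets no mirror perpendicularly.

\emph{Step 1: Closing the cycle.} Mark $r$ points in one period of this trajectory, all in the interior of edges and at least one in each edge. Choose the parity of $r$ so that $(-1)^r=\det g$, where the determinant of an isometry is that of its linear part. Extend the marking by $g$. This cuts the trajectory into pieces $\Gamma_i$ with $\Gamma_{i+r}=g\Gamma_i$. Each piece consists of one segment or of two non-parallel segments.

Choose isometries $T_1,\dots,T_r$ with $\det T_i=(-1)^i$ such that $T_i$ and $T_{i+1}$ agree at the common endpoint of $\Gamma_i$ and $\Gamma_{i+1}$. Their linear parts are otherwise arbitrary, so we have $r$ free angles. Let $\iota$ be the point reflection for which $\iota T_1g^{-1}$ agrees with $T_r$ at the final point of $\Gamma_r$. Put $T_{i+r}=\iota T_ig^{-1}$ for all $i$.

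Each $T_{i+1}T_i^{-1}$ reverses orientation and fixes the junction of $T_i\Gamma_i$ and $T_{i+1}\Gamma_{i+1}$. It is therefore the reflection in a line through that junction. Since $\iota^2$ is the identity, the pieces $T_i\Gamma_i$, $1\le i\le2r$, form a closed polygon $\Pi$. It has $2e$ edges, where $e=r+n'$. Its last $e$ edge vectors are the negatives of its first $e$.

\emph{Step 2: General position.} We claim that for generic angles no vertex $x$ of $\Pi$ lies on the line spanned by an edge $E$ that is not incident to it in the cyclic order.

One of the two paths in $\Pi\setminus E$ from $x$ to an endpoint of $E$ has between $1$ and $e-1$ edges. These edges and $E$ are pairwise distinct modulo $\iota$. Group the edge vectors of this path by the index of their piece modulo $r$. Every non-empty group has a non-zero sum, because the two segments of a piece are not parallel.

If some group belongs to a piece other than that of $E$, then it can be rotated independently of $E$ and of the other groups. Otherwise the path consists, up to sign, of the other segment of the piece of $E$. In both cases the cross product of $E$ with the sum of the edge vectors of the path is a non-zero analytic function of the angles. There are finitely many pairs $(x,E)$, so the claim follows. Fix such angles. In particular, consecutive edges of $\Pi$ are then not parallel.

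\emph{Step 3: The domain.} At each vertex, $\Pi$ is reflected transversally by an analytic arc. This arc is either an isometric copy of some $\gamma_j$ or one of the lines from Step 1. Every nearby trajectory of the cycle folds in the same way. The folded trajectory is closed, because $T_{i+2r}=T_ig^{-2}$ and $L_{j+2n'}=g^2L_j$.

Behind each vertex place a small closed topological disc with $C^\infty$ boundary, whose boundary contains a piece of the mirror around that vertex. By Step 2 these obstacles can be chosen pairwise disjoint, and so that each meets $\Pi$ only at its own reflection. Remove them from a large open disc. The result is a bounded domain with $C^\infty$ boundary in which $\Pi$ and all trajectories close to it are periodic. This contradicts (S).
\end{proof}

\end{document}
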